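\documentclass[12pt,reqno,fleqn]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Ci}{\mathcal C^\infty}
\newcommand{\K}{\mathcal K}
\newcommand{\cs}{\mbox{\upshape C}\ensuremath{{}^*}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Pair}{Pair}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\den}{den}

\title{The Arithmetic of Planck's Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

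\begin{abstract}
I study which Poisson manifolds have a strict deformation quantization with an asymptotic expansion, and for which values of $\hbar$. This turns out to be a Diophantine problem involving arbitrary varieties. For any real algebraic variety $X$ defined over $\Q$, I construct a family of Poisson structures parametrized by $X$. They are real analytic, regular, and integrable to Hausdorff symplectic groupoids, and they extend smoothly to a closed manifold. At a smooth point of $X$, a quantization of order $N\geq3$ exists if and only if the point can be approximated, in a precise sense, by rational points of $X$. The star product and the \cs-algebras are not fixed in advance.

In one family, which depends polynomially on a single real parameter, the set of quantizable members is not Borel. So there is no Borel criterion for quantizability, and no Borel rule that selects the allowed values of $\hbar$.
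\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A Poisson manifold can be quantized formally or analytically. Formally, there is no obstruction, since Kontsevich \cite{kon} has shown that star products always exist. In the analytic version, due to Rieffel \cite{rie}, $\hbar$ is a number and the observables generate a \cs-algebra. In the best examples the two fit together, and the product of operators is asymptotic to a star product as $\hbar\to0$.

This last requirement restricts $\hbar$. For a sphere of area $2\pi$, the usual quantization exists only when $\hbar^{-1}$ is an integer. Hawkins \cite{planck} has explained such restrictions as Bohr-Sommerfeld conditions on a symplectic groupoid, so that the allowed values of $\hbar$ are produced by the geometry.

When the periods of the symplectic form are incommensurable, no rescaling makes them all integral. The remedy proposed in \cite[\S5]{planck} is to let the Poisson structure vary nonlinearly with $\hbar$, along a curve that passes through infinitely many integral points. For two spheres whose areas are in the golden ratio, these points are given by Fibonacci numbers. Hawkins and Haynes \cite{h-h} showed that the corresponding approximation problem has a solution for every ratio.

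This suggests that arithmetic only determines \emph{which} values of $\hbar$ are allowed, and that the existence of a quantization is governed by some geometric integrability condition. The search for such a condition is the aim of the symplectic groupoid program \cite{wei,groupoid}; see also the proposal of Connes and Marcolli reported in \cite{kha}.

I will show that no Borel condition can play this role. The periods of a symplectic form can be varied freely, but those of a Poisson structure cannot. The Jacobi identity can confine them to an arbitrary variety, and their quantum corrections are then confined to the same variety. Quantization requires integer points on it.

\subsection{Background}
If only the leading term of the commutator is prescribed, then every Poisson manifold has a strict quantization, by a theorem of Li \cite{li}. His construction does not even use the Jacobi identity. For this reason, Hawkins \cite{sphere} introduced quantizations of order $N$, and proved an integrality condition for them on $S^2$. Fedosov \cite{fed} had obtained integrality conditions for symplectic manifolds under a hypothesis on traces. Existence results include those of Natsume, Nest, and Peter \cite{n-n-p} for a class of symplectic manifolds with trivial $\pi_2$, and of Landsman and Ramazan \cite{l-r} for duals of integrable Lie algebroids.

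Several of the tools used here are familiar. The holonomy argument in Section~\ref{Holonomy} is a version of Dirac's argument for the quantization of magnetic charge. Star products with formal magnetic fields were studied in \cite{bnpw}. The operators in Section~\ref{Quantization} are a version of the magnetic Weyl calculus \cite{k-o,m-p}. Encoding arbitrary equations in a geometric problem is in the spirit of Mn\"ev \cite{mne} and Vakil \cite{vak}, and the use of trees to rule out Borel criteria is standard in descriptive set theory \cite{kec,f-r-w}.

\subsection{Strict deformation quantization}
A \emph{star product} on a Poisson manifold $(M,\Pi)$ will mean an associative product $f\star g=\sum_j\hbar^jC_j(f,g)$ on $\Ci(M)[[\hbar]]$ with unit $1$, where the $C_j$ are bidifferential operators,
\[
C_0(f,g)=fg\ ,\qquad C_1(f,g)-C_1(g,f)=i\{f,g\}\ ,\qquad \overline{f\star g}=\bar g\star\bar f\ .
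\]

\begin{definition}
\label{Quantization def}
Let $I\subset\R_+$ be the set of terms of a sequence converging to $0$. A \emph{quantization of order $N$} of $(M,\Pi)$ over $I$ consists of a star product, \cs-algebras $A_\hbar$ for $\hbar\in I$, and continuous ${}^*$-linear maps $Q_\hbar:\Ci_c(M)\to A_\hbar$, such that for all $f,g\in\Ci_c(M)$, as $\hbar\to0$,
\begin{gather}
\norm{Q_\hbar(f)}\to\sup\abs f\ ,\label{norm}\\
\Bigl\|Q_\hbar(f)Q_\hbar(g)-\sum_{j=0}^N\hbar^jQ_\hbar[C_j(f,g)]\Bigr\|=o(\hbar^N)\ .\label{order}
\end{gather}
It is of \emph{order $\infty$} if this holds for every $N$.
\end{definition}

These axioms produce a continuous field over $I\cup\{0\}$ with fiber $\mathcal C_0(M)$ at $0$. This is the definition of \cite{sphere}, with two regularity assumptions added: each $Q_\hbar$ is continuous, and the expansion is the beginning of a differential star product. A quantization over a larger set of values of $\hbar$ restricts to one over a sequence. No traces are assumed, and the algebras $A_\hbar$ are arbitrary.

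\subsection{Results}
Fix an even integer $\kappa\geq2$, and let $X\subseteq\R^d$ be the (nonempty) zero set of finitely many polynomials with rational coefficients and degree at most $\kappa$. Write $X(\Q)=X\cap\Q^d$, and let $\den w$ be the least common denominator of $w\in\Q^d$.

\begin{definition}
\label{Approximable}
A point $z\in X$ is \emph{approximable to order $N$} if there exist points $w_i\in X(\Q)$, integers $h_i\to\infty$ with $h_i$ divisible by $(\den w_i)^\kappa$, and vectors $d_j\in\R^d$, such that
\[
w_i=z+d_1h_i^{-1}+\dots+d_{N-1}h_i^{-(N-1)}+o\bigl(h_i^{-(N-1)}\bigr)\ .
\]
For $N=\infty$, one sequence must satisfy this for every finite $N$.
\end{definition}
With $X=\R$ and $\kappa$ replaced by $1$, this would be the order $N-1$ rational approximation of \cite{h-h}, which always exists.

\begin{thm}
\label{Main}
There exist a closed manifold $\bar M$, an open subset $M\subset\bar M$, and Poisson structures $\Pi_z$ on $\bar M$ for $z\in X$, depending polynomially on $z$, with the following properties. On $M$, each $\Pi_z$ is real analytic, has constant corank $1$, and is integrable to a Hausdorff symplectic groupoid. If $3\leq N\leq\infty$ and $X$ is a smooth submanifold near $z$, then these are equivalent:
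\begin{enumerate}
\item[(a)] $(\bar M,\Pi_z)$ has a quantization of order $N$;
\item[(b)] $(M,\Pi_z)$ has a quantization of order $N$;
\item[(c)] $z$ is approximable to order $N$.
\end{enumerate}
The implications {\upshape(a)$\Rightarrow$(b)$\Rightarrow$(c)} hold at every $z\in X$, and {\upshape(a)} holds at every $z\in X(\Q)$.
\end{thm}
The proof also determines exactly which sets $I$ can occur. In the simplest cases the answer is already complicated.

\begin{thm}
\label{Line}
Take $X=\R$ and $\kappa=4$, and let $E_N\subset\R$ be the set of $z$ for which $\Pi_z$ has a quantization of order $N$, where $3\leq N\leq\infty$.
\begin{enumerate}
\item $E_N$ contains the rational numbers and the Liouville numbers, contains no algebraic irrational, and has Hausdorff dimension $\frac12$.
\item There is no Borel set $E$ with $E_\infty\subseteq E\subseteq E_3$. In particular, $E_N$ is not Borel.
\item There is no Borel map from $\R$ to sequences that assigns, to each $z\in E_\infty$, a set $I$ over which $\Pi_z$ has a quantization of order $3$.
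\end{enumerate}
\end{thm}
Thus quantizability cannot be characterized by any countable combination of Borel conditions on the Poisson structure, even among regular, analytic, integrable ones. I will also show that, for every $N\geq3$, order $N$ is strictly weaker than order $N+1$. These results say nothing about order $2$.

\subsection{Other notation}
Repeated indices $a,b,c$ are summed. A $2$-form is written $\sigma=\frac12\sigma_{ab}\,d\theta^a\wedge d\theta^b$. Commutators of formal series are taken with the star product. The universal cover of $W$ is $\tilde W$, and I use the same symbol for a form and its pullbacks. $\T^J$ is the torus $\R^J/\Z^J$.

\subsection{Outline}
In Section~\ref{Manifolds}, I construct the Poisson manifolds and translate Definition~\ref{Approximable} into a Bohr-Sommerfeld condition. In Section~\ref{Necessity}, I show that every quantization satisfies this condition. In Section~\ref{Quantization}, I construct a quantization whenever it is satisfied. In Section~\ref{Examples}, I look at particular varieties and prove Theorem~\ref{Line}.

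\section{Poisson Manifolds from Varieties}
\label{Manifolds}
\subsection{Construction: motivation}
Let $W\subset\R^n$ be open, with coordinates $\theta^a$, and let $\tau\in\Omega^1(W)$ and $\alpha,\beta\in\Omega^2(W)$. On $M=W\times\R^n\times\R$, with coordinates $(\theta,p,t)$, consider the brackets
\begin{equation}
\label{brackets}
\{\theta^a,p_b\}=\delta^a_b\ ,\qquad\{t,p_a\}=\tau_a\ ,\qquad\{p_a,p_b\}=\beta_{ab}+t\,\alpha_{ab}\ ,
\end{equation}
with $\{\theta^a,\theta^b\}=\{\theta^a,t\}=0$. The Jacobi identity is equivalent to
\begin{equation}
\label{jacobi}
d\tau=0\ ,\qquad d\alpha=0\ ,\qquad d\beta=-\tau\wedge\alpha\ .
\end{equation}

On $\tilde W$, write $\tau=d\varphi$. The function $u:=t-\varphi$ is a Casimir, and its level sets are copies of $T^*\tilde W$ with the magnetic field
\begin{equation}
\label{field}
\sigma_u:=\beta+(u+\varphi)\,\alpha\ .
\end{equation}
The term $\varphi\alpha$ is not closed. Its differential $\tau\wedge\alpha$ has to be compensated by magnetic monopoles, that is, by flux through spheres in $W$. The monopole charges are therefore \emph{bilinear} in $\tau$ and $\alpha$.

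The plan is to choose $W$ so that these charges form a matrix of rank $1$, whose entries also obey prescribed linear relations. Any polynomial equations can be written in this way.

\subsection{Matrices of rank one}
Let $J$ be the set of multi-indices $\mu\in\Z_{\geq0}^d$ with $\abs\mu\leq\kappa/2$. For $w\in\R^d$, define a $J\times J$ matrix by $x(w)_{\mu\nu}:=w^{\mu+\nu}$.

\begin{definition}
Let $\Lambda$ be the space of real $J\times J$ matrices $x$ such that $x_{\mu\nu}=x_{\mu+\nu}$ depends only upon $\mu+\nu$, and $\sum_\gamma a_\gamma x_\gamma=0$ for each defining polynomial $\sum_\gamma a_\gamma z^\gamma$ of $X$. Let $\Lambda_\Z\subset\Lambda$ be the lattice of integer matrices, with basis $e_1,\dots,e_L$. Write $x=\sum_\ell x_\ell e_\ell$ for $x\in\Lambda$. Finally, let
\[
V:=\{\lambda\,x(w)\mid\lambda>0,\ w\in X\}\subset\Lambda\ .
\]
\end{definition}

\begin{lem}
\label{Veronese}
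A matrix $x\in\Lambda$ lies in $V$ if and only if $x_{00}>0$ and
\begin{equation}
\label{minors}
x_{00}\,x_{\mu\nu}=x_{\mu0}\,x_{0\nu}\quad\text{for all }\mu,\nu\in J\ .
\end{equation}
The points of $V\cap\Lambda_\Z$ are the matrices $h\,x(w)$, where $w\in X(\Q)$ and $h$ is a positive multiple of $(\den w)^\kappa$.
\end{lem}
\begin{proof}
Points of $V$ satisfy \eqref{minors}. Conversely, normalize $x_{00}=1$, so that $x_{\mu+\nu}=x_\mu x_\nu$. Let $w$ be the vector of entries $x_\mu$ with $\abs\mu=1$. By induction $x=x(w)$, and the linear relations say that $w\in X$.

If $h\,x(w)$ is integral, then $h\in\Z$, $w\in\Q^d$, and $h$ times the $\kappa$'th power of each coordinate of $w$ is an integer. Prime by prime, this says that $(\den w)^\kappa$ divides $h$. The converse is clear.
\end{proof}

\begin{definition}
\label{BS}
A set $I$ satisfies the \emph{Bohr-Sommerfeld condition of order $N$} at $z$ if there exist $c_j\in\Lambda$ and, for all small $\hbar\in I$, points $k_\hbar\in V\cap\Lambda_\Z$ such that
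\begin{equation}
\label{bs}
k_\hbar=\hbar^{-1}x(z)+c_0+c_1\hbar+\dots+c_{N-2}\hbar^{N-2}+o(\hbar^{N-2})\ .
\end{equation}
For $N=\infty$, this is required for every finite $N$.
\end{definition}

\begin{lem}
\label{Translation}
Such a set $I$ exists if and only if $z$ is approximable to order $N$.
\end{lem}
\begin{proof}
Given an approximation, take $\hbar=h_i^{-1}$ and $k_\hbar=h_i\,x(w_i)$, after discarding repeated values of $h_i$.

Conversely, write $k_\hbar=h\,x(w)$ as in Lemma~\ref{Veronese}. The $00$ entry of \eqref{bs} can be inverted to express $\hbar$ as a polynomial in $h^{-1}$, beginning with $h^{-1}$, up to $o(h^{-N})$. The coordinates of $w$ are ratios of entries of $\hbar k_\hbar$ to its $00$ entry. They are therefore polynomials in $\hbar$, and hence in $h^{-1}$, up to $o(h^{-(N-1)})$.
\end{proof}

\subsection{Construction: topology}
\label{Topology}
Define closed manifolds
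\[
B:=\bigl((\T^2)^J\times S^3\bigr)/\{\pm1\}\ ,\qquad Y:=\T^J\times B\ ,
\]
where $-1$ acts by negation on both factors. Note that $H_1(B;\R)=0$ and $\pi_2(Y)=0$. Let $\tau_\mu$ be the coordinate $1$-forms on $\T^J$. Let $\alpha_\nu\in\Omega^2(B)$ be induced by $4\pi$ times the standard area form of the $\nu$'th torus. The class of $\alpha_\nu/2\pi$ is integral, being the transfer of an integral class from the double cover.

Choose integral lifts of the classes $[\tau_\mu]$ and $[\alpha_\nu/2\pi]$. Their products give classes $\zeta_\ell\in H^3(Y;\Z)$, for $\ell=1,\dots,L$, such that $2\pi\zeta_\ell$ is represented by
\[
\omega_\ell:=\sum_{\mu,\nu}(e_\ell)_{\mu\nu}\,\tau_\mu\wedge\alpha_\nu\ .
\]

Let $F\to Y$ be the principal $K(\Z^L,2)$-fibration classified by these. The $\zeta_\ell$ are sums of products, so they vanish on $\pi_3(Y)$, and therefore
\[
\pi_1(F)=\pi_1(Y)\ ,\qquad\pi_3(Y,F)\cong\pi_2(F)\cong\Z^L\ ,
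\]
with trivial action of $\pi_1$. The classes $\zeta_\ell$ lift to classes $\hat\zeta_\ell\in H^3(Y,F;\Z)$ which are the coordinate functions on $\pi_3(Y,F)$.

The space $F$ has finite type, and all of this remains true if it is replaced by a finite $3$-skeleton. Embed a simplicial model of this skeleton in some $\R^n$, and let $W\Subset W'$ be two open regular neighborhoods, where $W$ has smooth boundary. By Whitney approximation, the map $W'\to Y$ can be taken to be real analytic. From now on $W$ takes the place of $F$. Let $S_1,\dots,S_L$ be the basis of $\pi_2(W)=H_2(\tilde W;\Z)$ dual to the $\hat\zeta_\ell$.

By the relative de~Rham theorem, there are $\beta_\ell\in\Omega^2(W')$ such that $d\beta_\ell=-\omega_\ell$ and
\begin{equation}
\label{relative}
\int_D\omega_\ell+\int_{\partial D}\beta_\ell=2\pi\,\hat\zeta_\ell(D)
\end{equation}
for any $3$-ball $D$ in $Y$ with boundary in $W$. Analytic forms compute the real cohomology of $W'$ \cite{car}, so $\beta_\ell$ can be made analytic by adding an exact form.

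\begin{definition}
For $y=(\lambda,w)\in\R\times X$, let $\Pi_y$ be the bivector \eqref{brackets} on $M=W\times\R^n\times\R$ with
\[
\tau=\sum_\mu w^\mu\tau_\mu\ ,\qquad\alpha=\lambda\sum_\nu w^\nu\alpha_\nu\ ,\qquad\beta=\lambda\sum_\ell x(w)_\ell\,\beta_\ell\ .
\]
For $z\in X$, let $\Pi_z:=\Pi_{(1,z)}$.
\end{definition}

Since $\tau\wedge\alpha=\lambda\sum_\ell x(w)_\ell\,\omega_\ell$, eq.~\eqref{jacobi} holds, and $\Pi_y$ is Poisson. It is analytic and has rank $2n$ everywhere. The form $\alpha$ integrates to $0$ over spheres, because $\pi_2(Y)=0$. By Stokes' theorem in $\tilde Y$, $\int_D\tau\wedge\alpha=\int_{\partial D}\varphi\alpha$. So \eqref{relative} shows that, for every $u$,
\begin{equation}
\label{periods}
\int_{S_\ell}\sigma_u=2\pi\lambda\,x(w)_\ell\ .
\end{equation}

\subsection{Integration}
\begin{lem}
\label{Integrable}
$(M,\Pi_y)$ is integrable to a Hausdorff symplectic groupoid.
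\end{lem}
\begin{proof}
On $\tilde W$, the form $\alpha$ has no periods, so $\alpha=d\eta$. In the coordinates $(\theta,p+u\eta,u)$, the brackets on $\tilde M$ do not depend upon $u$. So $\tilde M$ is the product of a simply connected symplectic manifold, $P$, with a line carrying the zero Poisson structure. It is integrated by $\Pair(P)\times T^*\R$, which has simply connected source fibers. The deck transformations therefore lift to automorphisms of this symplectic groupoid. They act freely and properly, because they do so on the base, and the quotient is the required groupoid.
\end{proof}

\subsection{Compactification}
\label{Compactification}
Write $W=\{\varrho>0\}$, where $d\varrho\neq0$ along the boundary. Let $r$ be a multiple of $e^{-1/\varrho}$ on $W$, so small that $\abs{dr}\leq\frac1{100}$ and $100\,r\,\sup_W\abs{d\varrho}\leq\varrho$. Replace $(p,t)$ with the coordinates
\[
v:=(r^2p,t)\in\R^{n+1}\ .
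\]
Compactify $\R^{n+1}$ to a sphere using $v':=v/(\abs v\log^2\abs v)$ as the chart at infinity, and regard $W$ as a subset of $S^n$. This makes $M$ an open subset of
\[
\bar M:=S^n\times S^{n+1}\ .
\]

Call a bidifferential operator on $M$ \emph{damped} if it is a finite sum of terms of the following kind, in the coordinates $(\theta,p,t)$. The coefficient is $t^l$ times a smooth function on $\overline W$, and at least $l+1$ of the derivatives are with respect to $p$.

\begin{lem}
\label{Damped}
A damped operator extends by $0$ to a smooth bidifferential operator on $\bar M$. In particular, $\Pi_y$ extends by $0$ to a Poisson structure on $\bar M$.
\end{lem}
\begin{proof}
In the coordinates $(\theta,v)$, a $p$-derivative is $r^2$ times a $v$-derivative. A $\theta$-derivative acquires a term of degree $0$ in $v$, whose coefficient is a derivative of $\log r$. So every term contains a factor of $r^2$ and has degree at most $-1$ in $v$. In the charts of $\bar M$, the coefficients and all of their derivatives are thus bounded by $r^2(1+\abs v)^{-1}$ times powers of $\varrho^{-1}$ and $\log(2+\abs v)$. They vanish to infinite order on the boundary of $M$. The Poisson bracket \eqref{brackets} is damped.
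\end{proof}

\section{Bohr-Sommerfeld Conditions}
\label{Necessity}
Throughout this section, $z\in X$ is fixed and $\star$ is an arbitrary star product on $(M,\Pi_z)$. I first attach quantum periods to $\star$. I then show that a quantization makes them integral, and that the Jacobi identity makes them a matrix of rank $1$.

\subsection{Quantum coordinates}
\begin{lem}
\label{Coordinates}
There exist real series $\Theta^a=\theta^a+O(\hbar)$, $T=t+O(\hbar)$, and $P_a=p_a+O(\hbar)$ such that
\[
[\Theta^a,\Theta^b]=0\ ,\qquad[\Theta^a,T]=0\ ,\qquad[\Theta^a,P_b]=i\hbar\,\delta^a_b\ .
\]
\end{lem}
\begin{proof}
Note that $\{\theta^a,\cdot\}=\partial/\partial p_a$. Suppose that $[\Theta^a,\Theta^b]=i\hbar^{j+1}f^{ab}+O(\hbar^{j+2})$, with $j\geq1$. By the Jacobi identity, $f^{ab}\,dp_a\wedge dp_b$ is closed in the $p$ variables. So $f^{ab}=\partial g^b/\partial p_a-\partial g^a/\partial p_b$ for some real functions $g^a$, and replacing $\Theta^a$ with $\Theta^a-\hbar^jg^a$ removes this term. This constructs the $\Theta^a$ by induction.

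In the same way, the leading error in $[\Theta^a,T]$, or in $[\Theta^a,P_b]-i\hbar\delta^a_b$ for fixed $b$, is a $1$-form that is closed in $p$. It is removed by subtracting a primitive from $T$ or $P_b$.
\end{proof}

The commuting elements $\Theta^a,T$ have a smooth functional calculus. For $f\in\Ci(W\times\R)$, define the value of $\Phi(f)$ at $(\theta_0,p_0,t_0)\in M$ by substituting $(\Theta,T)$ into the Taylor series of $f$ at $(\theta_0,t_0)$, using star products, and then evaluating at that point. At each order in $\hbar$, only boundedly many factors $\Theta^a-\theta_0^a$ or $T-t_0$ can be differentiated or corrected, and any other factor vanishes at the point. So each coefficient of $\Phi$ is a differential operator, and $\Phi(f)=f+O(\hbar)$.

For a polynomial, $\Phi(f)=f(\Theta,T)$. An identity between differential or bidifferential operators can be checked on polynomials, therefore
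\[
\Phi:\Ci(W\times\R)[[\hbar]]\to(\Ci(M)[[\hbar]],\star)
\]
is a ${}^*$-homomorphism. Being local, it also applies to functions defined over open subsets of $W$.

The image of $\Phi$ is the whole commutant of the $\Theta^a$. Indeed, the leading coefficient of an element of the commutant is independent of $p$, so it can be subtracted using $\Phi$. By the Jacobi identity, $[T,P_a]$ and $[P_a,P_b]$ lie in this commutant. So, there are real series $\tau^\hbar=\tau+O(\hbar)$ and $\sigma^\hbar=\beta+t\alpha+O(\hbar)$, with coefficients depending upon $(\theta,t)$, such that
\begin{equation}
\label{normal form}
[\Phi(f),P_a]=i\hbar\,\Phi(D_af)\ ,\qquad[P_a,P_b]=i\hbar\,\Phi(\sigma^\hbar_{ab})\ ,
\end{equation}
where $D_a:=\partial/\partial\theta^a+\tau^\hbar_a\,\partial/\partial t$. (The first equation is again checked on polynomials.) Two more applications of the Jacobi identity give
\begin{equation}
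\label{bianchi}
[D_a,D_b]=0\ ,\qquad D_a\sigma^\hbar_{bc}+D_b\sigma^\hbar_{ca}+D_c\sigma^\hbar_{ab}=0\ .
\end{equation}

\subsection{Quantum periods}
In the coordinates $(\theta,u)$ on $\tilde W\times\R$, we have $D_a=\partial/\partial\theta^a+O(\hbar)$. There exists a real series $U=u+O(\hbar)$ with $D_aU=0$, because at each order the error is a $1$-form that is closed in $\theta$, by \eqref{bianchi}, and $\tilde W$ is simply connected.

Every series on $\tilde W\times\R$ can be written uniquely as a series of functions of $(\theta,U)$, and then $D_a$ is the partial derivative in $\theta^a$. The common kernel of the $D_a$ is
\[
\K:=\{f(U)\mid f\in\Ci(\R)[[\hbar]]\}\ .
\]
Each $g\in\pi_1(W)$ acts on $\K$ by composition with a formal diffeomorphism, $\gamma_g$, of the line. Modulo $\hbar$, this is the translation by $\mp\int_g\tau$, the sign being a matter of convention. By \eqref{bianchi}, $\sigma^\hbar$ is a closed, equivariant, $\K$-valued $2$-form on $\tilde W$.

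\begin{definition}
The \emph{quantum period} of a sphere $S\in\pi_2(W)$ is $\int_S\sigma^\hbar\in\K$. Let
\[
Z:=\sum_\ell\Bigl(\int_{S_\ell}\sigma^\hbar\Bigr)e_\ell\in\K\otimes\Lambda\ .
\]
\end{definition}
By eq.~\eqref{periods}, $Z=2\pi\,x(z)+O(\hbar)$.

\subsection{Holonomy}
\label{Holonomy}
Now suppose that $\star$ belongs to a quantization of finite order $N\geq3$. Adjoin a unit to $A_\hbar$ if necessary. For a series $f=\sum\hbar^jf_j$ with coefficients supported in a compact set, write $\hat f:=\sum_{j\leq N}\hbar^jQ_\hbar(f_j)$, so that
\begin{equation}
\label{hat}
\hat f\,\hat g=\widehat{f\star g}+o(\hbar^N)\ .
\end{equation}
Since $I$ is a sequence and the $Q_\hbar$ are continuous, the Banach-Steinhaus theorem makes this uniform over compact families of functions with a common compact support.

Let $S:[0,1]^2\to\tilde W$ be a smooth map that is constant, equal to $m$, near the boundary, and let $Z_S$ be its quantum period. Choose $\epsilon>0$ such that the closed $\epsilon$-ball about each point of the image projects into $W$. I identify each such ball with its projection, so that $U$ is defined over it.

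\begin{lem}
\label{Dirac}
Let $\chi\in\Ci_c(M)$ be supported where $\abs{\theta-m}<\epsilon/2$. There is a real function $\psi\in\Ci_c(M)$, supported where $\abs{\theta-m}<\epsilon$ and equal to $1$ near the support of $\chi$, with this property. For any real polynomial $c(\hbar)$ of degree less than $N$, if $G:=\psi\,\Phi(Z_S-c)$, then
\[
\bigl(e^{ic/\hbar}e^{i\hat G/\hbar}-1\bigr)\hat\chi=o(\hbar^{N-2})\ .
\]
\end{lem}
\begin{proof}
The idea is to carry $\hat\chi$ around $S$ with a flat connection. Let $s=(s_1,s_2)$ be the coordinates on the square, and let $\partial_1,\partial_2$ be the derivatives in these.

For $\abs\xi<\epsilon$, pull $\sigma^\hbar$ back by the translated sphere $S+\xi$. The result is a $\K$-valued $2$-form supported in the interior of the square, and its integral is $Z_S$. Fix a function $\rho\in\Ci_c(0,1)$ with integral $1$. By the compactly supported Poincar\'e lemma, this $2$-form has a real primitive $\lambda_1ds_1+\lambda_2ds_2$, smooth in $(\xi,U)$, which equals $Z_S\,\rho(s_2)\,ds_2$ near the side $s_1=1$ and vanishes near the other three sides. Over the ball $\abs{\theta-S(s)}<\epsilon$, substitute $\xi=\theta-S(s)$ and define
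\[
H_j(s):=\partial_jS^a\,P_a+\Phi(\lambda_j)\ ,\qquad j=1,2\ .
\]
By \eqref{normal form}, the $\xi$-derivatives of $\lambda_j$ in $\partial_1H_2-\partial_2H_1$ cancel against those in the commutator, and
\begin{equation}
\label{flat}
\partial_1H_2-\partial_2H_1+\tfrac i\hbar[H_1,H_2]=\Phi\bigl(\partial_1\lambda_2-\partial_2\lambda_1-\sigma^\hbar_{ab}\,\partial_1S^a\partial_2S^b\bigr)=0\ .
\end{equation}

Next, solve the formal Heisenberg equation
\[
\partial_1\chi(s)+\tfrac i\hbar[H_1(s),\chi(s)]=0\ ,\qquad\chi(0,s_2)=\chi\ .
\]
At each order, this is a transport equation along the Hamiltonian flow of the leading term of $H_1$. That flow preserves $\theta-S(s)$ and $u$, and it changes $p$ at a rate that is independent of $p$. So a solution exists, and all of its coefficients are supported where $\abs{\theta-S(s)}<\epsilon/2$ and $(p,t)$ lies in a fixed compact set.

Choose a cutoff $\psi(s)=\psi_1(\theta-S(s))\,\psi_2(p,t)$ that equals $1$ near these supports, where $\psi_1$ is supported in the $\epsilon$-ball. Let $\psi$ be its value on the boundary of the square. Let $\hat H_j$ be the self-adjoint operator associated to $\psi(s)H_j(s)$, and let
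\[
\Omega:=\partial_1\hat H_2-\partial_2\hat H_1+\tfrac i\hbar[\hat H_1,\hat H_2]\ .
\]
By \eqref{hat}, \eqref{flat}, and locality of the star product, $\Omega$ is bounded as $\hbar\to0$, and
\[
\Omega\,\hat\chi(s)=o(\hbar^{N-1})\ ,\qquad\partial_1\hat\chi(s)+\tfrac i\hbar[\hat H_1,\hat\chi(s)]=o(\hbar^{N-1})\ .
\]

Define unitaries $R(s)$ by $i\hbar\,\partial_1R=\hat H_1R$ and $R(0,s_2)=1$. The last estimate shows that
\begin{equation}
\label{egorov}
R(s)\,\hat\chi=\hat\chi(s)\,R(s)+o(\hbar^{N-1})\ .
\end{equation}
A direct computation gives
\[
\partial_1\bigl(R^*(i\hbar\,\partial_2R-\hat H_2R)\bigr)=-R^*\Omega R\ ,
\]
and the expression being differentiated vanishes at $s_1=0$. Multiply on the right by $\hat\chi$, integrate over $s_1$, and use \eqref{egorov}. This shows that, at $s_1=1$,
\[
(i\hbar\,\partial_2R-\hat H_2R)\,\hat\chi=o(\hbar^{N-1})\ .
\]
On that side, $\hat H_2=\rho(s_2)(c\,\hat\psi+\hat G)$. Since $\psi\star\chi(s)=\chi(s)$, eq.~\eqref{egorov} allows us to replace $\hat\psi$ with $1$. Therefore the $s_2$-derivative of
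\[
\exp\Bigl(\tfrac i\hbar(c+\hat G)\int_0^{s_2}\rho\Bigr)R(1,s_2)\,\hat\chi
\]
is $o(\hbar^{N-2})$. Finally, $R(1,0)=R(1,1)=1$, because $H_1$ vanishes for $s_2=0,1$.
\end{proof}

\begin{lem}
\label{Integrality}
Write $Z_S=\sum_j\hbar^jf_j(U)$. The functions $f_0,\dots,f_{N-1}$ are constant, and
\[
\hbar^{-1}f_0+f_1+\dots+\hbar^{N-2}f_{N-1}\in2\pi\Z+o(\hbar^{N-2})\ .
\]
\end{lem}
\begin{proof}
By \eqref{norm} and \eqref{order}, $Q$ defines an isometric ${}^*$-homomorphism from $\mathcal C_0(M)$ to $\prod_\hbar A_\hbar/\bigoplus_\hbar A_\hbar$, and the same is true along any subsequence of $I$. This lets us read off classical limits of identities.

We know that $f_0$ is constant. Let $1\leq j\leq N-1$, suppose that $f_0,\dots,f_{j-1}$ are constant, and apply Lemma~\ref{Dirac} with $c=\sum_{l<j}\hbar^lf_l$. In this case,
\[
\hat G/\hbar=\hbar^{j-1}Q_\hbar[\psi f_j(u)]+O(\hbar^j)\ .
\]
I claim that $f_j$ is constant and $e^{i(c+\hbar^jf_j)/\hbar}=1+o(\hbar^{j-1})$.

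If $j=1$, pass to a subsequence along which $e^{ic/\hbar}$ converges to some $\omega$. The classical limit of Lemma~\ref{Dirac} is $(\omega\,e^{if_1(u)}-1)\chi=0$. As $\chi$ is arbitrary, $e^{-if_1(u)}=\omega$ for all $u$. So $f_1$ is constant, and $\omega$ does not depend upon the subsequence. This proves the claim.

If $j\geq2$, then $\delta:=e^{ic/\hbar}-1$ tends to $0$ by the previous step. Expanding the exponential in Lemma~\ref{Dirac} gives
\[
\bigl(\hbar^{1-j}\delta+i\,Q_\hbar[\psi f_j(u)]\bigr)\hat\chi=o(1)\ .
\]
So $\hbar^{1-j}\delta$ is bounded, and any subsequential limit equals $-if_j(u)$ for all $u$. Again this proves the claim. The case $j=N-1$ is the statement of the lemma.
\end{proof}

\subsection{The rank}
\begin{lem}
\label{Rank}
If $Z$ is constant modulo $\hbar^3$, then it satisfies \eqref{minors} modulo $\hbar^3$.
\end{lem}
\begin{proof}
Recall that $\pi_1(W)=\Z^J\times\pi_1(B)$. The second factor acts trivially on $\K$. Indeed, $\tau$ vanishes on it, so it acts trivially modulo $\hbar$. The first nontrivial order of the action would then be a homomorphism from $\pi_1(B)$ to a real vector space, and $H_1(B;\R)=0$. So $\K$ is a local system on $Y$ that is pulled back from $\T^J$. For the rest of the proof, I work modulo $\hbar^3$.

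The form $\sigma^\hbar$ defines a class in $H^2(W;\K)$. Consider the exact sequence
\[
H^2(W;\K)\to H^3(Y,W;\K)\to H^3(Y;\K)\ .
\]
The pair $(Y,W)$ is $2$-connected, so by the relative Hurewicz theorem, the middle group is $\Hom_{\pi_1}(\pi_3(Y,W),\K)$. The image of $[\sigma^\hbar]$ assigns to a ball the quantum period of its boundary, so it is $\sum_\ell Z_\ell\,\hat\zeta_\ell$. By exactness,
\[
\sum_{\mu,\nu}Z_{\mu\nu}\,[\tau_\mu\wedge\alpha_\nu]=0\in H^3(Y;\K)\ .
\]
Pull this back to the product of $\T^J$ with the $\nu$'th $2$-torus, and integrate over that torus. This shows that $\sum_\mu Z_{\mu\nu}[\tau_\mu]=0\in H^1(\T^J;\K)$. In other words, if $\gamma_\mu$ are the commuting formal diffeomorphisms given by the generators of $\Z^J$, then there exist $f_\nu\in\K$ with
\[
f_\nu\circ\gamma_\mu-f_\nu=Z_{\mu\nu}\ .
\]

Fix $\mu$ and $\nu$, and let $f:=Z_{0\nu}f_0-Z_{00}f_\nu$. This satisfies
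\[
f\circ\gamma_0=f\ ,\qquad f\circ\gamma_\mu=f+\Delta\ ,\qquad\text{where }\Delta:=Z_{\mu0}Z_{0\nu}-Z_{00}Z_{\mu\nu}\ .
\]
The form $f\,df_0$ is $\gamma_0$-invariant, so the formal integral
\[
\int_a^{\gamma_0(a)}f\,df_0
\]
does not depend upon $a\in\R[[\hbar]]$. On the other hand, replacing $a$ with $\gamma_\mu(a)$ and changing variables adds $\Delta\int_a^{\gamma_0(a)}df_0=\Delta Z_{00}$ to it. Since $Z_{00}=2\pi+O(\hbar)$ is invertible, $\Delta=0$.
\end{proof}

\begin{thm}
\label{Necessary}
If $3\leq N\leq\infty$ and $(M,\Pi_z)$ has a quantization of order $N$ over $I$, then $I$ satisfies the Bohr-Sommerfeld condition of order $N$ at $z$.
\end{thm}
\begin{proof}
Let $N$ be finite, and apply Lemma~\ref{Integrality} to each $S_\ell$. This shows that $Z$ is constant modulo $\hbar^N$, and gives $k_\hbar\in\Lambda_\Z$ satisfying \eqref{bs}. If $Z'$ is the truncation of $Z$ at degree $2$, then
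\[
k_\hbar=\frac{Z'(\hbar)}{2\pi\hbar}+o(\hbar)\ .
\]
By Lemma~\ref{Rank}, the difference of the two sides of \eqref{minors} for $k_\hbar$ is
\[
\hbar^{-2}O(\hbar^3)+\hbar^{-1}o(\hbar)=o(1)\ .
\]
It is also an integer, so it vanishes for small $\hbar$. By Lemma~\ref{Veronese}, $k_\hbar\in V$.

For small $\hbar$, $k_\hbar$ is determined by the first two terms of \eqref{bs}. So the case $N=\infty$ follows from the finite cases.
\end{proof}

\begin{remark}
The threshold $N=3$ appears in this last step. At order $2$, the minors of $k_\hbar$ would only be $o(\hbar^{-1})$.
\end{remark}

\section{Quantization}
\label{Quantization}
\subsection{Operators}
Let $0<\hbar\leq1$ and $y=(\lambda,w)\in\R\times X$, and suppose that $\hbar^{-1}\lambda\,x(w)\in\Lambda_\Z$. By \eqref{periods}, for each $u\in\R$ there is a Hermitian line bundle $L_u\to\tilde W$ with a connection of curvature $-i\sigma_u/\hbar$. I will use the Hilbert space $\bigoplus_uL^2(\tilde W,L_u)$.

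Let $a(m,\xi,t)$ be a function on $W\times\R^n\times\R$, supported where $\hbar\abs\xi\leq3r(m)$. Define an operator $[a]$ as follows. On the summand $u$, its kernel at the pair of points $m\pm\frac12\hbar\xi\in\tilde W$ is
\[
\hbar^{-n}\,a\bigl(m,\xi,u+\varphi(m)\bigr)
\]
times parallel transport along the segment from $m-\frac12\hbar\xi$ to $m+\frac12\hbar\xi$. The kernel vanishes at all other pairs.

Choose a real function $\vartheta_0\in\Ci_c[0,1)$ that equals $1$ near $0$. For $f\in\Ci(\bar M)$, define
\begin{gather*}
\check f(m,\xi,t):=(2\pi)^{-n}\int e^{ip\cdot\xi}f(m,p,t)\,dp\ ,\\
\Op(f):=\bigl[\vartheta_0(\hbar\abs\xi/r(m))\,\check f\bigr]\ .
\end{gather*}
Note that $\Op(\bar f)=\Op(f)^*$.

To see that this makes sense, use a dyadic partition of unity in $v$ to write
\[
f=f_\infty(\theta)+\sum_{j\geq1}f_j\ ,
\]
where $f_\infty$ is the value at $v=\infty$, and $f_j$ is supported where $\abs v\leq2^j$, and where $\abs v\geq2^{j-2}$ if $j>1$. The term $f_\infty$ gives a multiplication operator. Because of the choice of chart at infinity, every derivative of $f_j$ in the variables $(\theta,2^{-j}v)$ is $O(j^{-2})$. So, with $\ell_j:=2^{-j}r(m)^2$,
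\begin{equation}
\label{dyadic}
\check f_j(m,\xi,t)=\ell_j^{-n}F_j(m,\xi/\ell_j,2^{-j}t)\ ,
\end{equation}
where $F_j$ and all of its derivatives are rapidly decreasing in the second variable, with bounds $O(j^{-2})$. In particular, $\abs{\check f_j}$ is bounded by a multiple of $j^{-2}\mathcal E_j$, where
\[
\mathcal E_j:=\ell_j^{-n}(1+\abs\xi/\ell_j)^{-n-1}\ .
\]

On the support of any of these kernels, $r$ has comparable values at $m$ and at both endpoints. So, by Schur's test, $\norm{[a]}$ is bounded by a universal constant whenever $\abs a\leq\mathcal E_j$ or $\abs a\leq\mathcal E_j*\mathcal E_k$ (convolution in $\xi$). Summing over $j$ shows that $\norm{\Op(f)}$ is bounded by a fixed $\mathcal C^l$-norm of $f$, independently of $\hbar$ and $y$.

\begin{lem}
\label{Lower}
If $\hbar\to0$ while $y$ stays in a compact set, then $\liminf\norm{\Op(f)}\geq\sup_M\abs f$.
\end{lem}
\begin{proof}
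Given $(\theta_0,p_0,t_0)\in M$, lift $\theta_0$ to $\tilde W$ and take $u=t_0-\varphi(\theta_0)$. Trivialize $L_u$ near $\theta_0$ by radial parallel transport, and consider the unit vector
\[
\hbar^{-n/4}\,g\bigl(\hbar^{-1/2}(\theta-\theta_0)\bigr)\,e^{ip_0\cdot\theta/\hbar}\ ,
\]
where $g\in\Ci_c(\R^n)$ has $L^2$-norm $1$. On its support, parallel transport along a segment of length $\hbar\abs\xi$ is $1+O(\hbar^{1/2}\abs\xi)$. By dominated convergence and Fourier inversion, the expectation value of $\Op(f)$ converges to $f(\theta_0,p_0,t_0)$.
\end{proof}

\subsection{The product}
\begin{lem}
\label{Product}
For each $y\in\R\times X$, there is a star product $\sum_l\hbar^lC^y_l$ on $(\bar M,\Pi_y)$, whose terms are polynomial in $y$ and vanish outside $M$ for $l\geq1$, such that for every $N$,
\[
\Op(f)\Op(g)=\sum_{l=0}^N\hbar^l\Op[C^y_l(f,g)]+O(\hbar^{N+1})\ .
\]
This is uniform for $y$ in a compact set.
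\end{lem}
\begin{proof}
Composing kernels shows that $\Op(f)\Op(g)=[a]$, where
\begin{equation}
\label{composition}
a(m,\xi,t)=\int_{\eta+\eta'=\xi}\vartheta\,\check f(m_1,\eta,t_1)\,\check g(m_2,\eta',t_2)\,e^{i\Psi/\hbar}\,d\eta\ .
\end{equation}
Here $m_1=m+\frac12\hbar\eta'$ and $m_2=m-\frac12\hbar\eta$; for $j=1,2$, $t_j=t+\int_m^{m_j}\tau$; and $\vartheta$ is the product of the two cutoffs. The phase $\Psi$ is the flux of $\sigma_u$ through the triangle formed by the three segments, where $u+\varphi(m)=t$. It has the form
\[
\Psi=\hbar^2\,\Psi_{ab}(m,\hbar\eta,\hbar\eta',t)\,\eta^a\eta'^{\,b}\ ,
\]
where $\Psi_{ab}$ is smooth, affine in $t$, and equal to $-\frac12(\beta_{ab}+t\alpha_{ab})$ when $\hbar=0$. On the support of $\vartheta$, the points $m_1$ and $m_2$ lie within $r(m)$ of $m$.

The integrand of \eqref{composition} is smooth in $\hbar\in[0,1]$, and $\vartheta=1$ near $\hbar=0$. Expand it at $\hbar=0$. Multiplication by $\eta$ or $\eta'$ corresponds to $i\,\partial/\partial p$ acting on $f$ or $g$, so the coefficient of $\hbar^l$ in $a$ is the Fourier transform of $C^y_l(f,g)$, for a bidifferential operator $C^y_l$. Its coefficients are polynomials in $t$ and the derivatives of $\tau$, $\alpha$, and $\beta$. The first two terms are $fg$ and $\frac i2\{f,g\}$.

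Each power of $\hbar$ in this expansion comes either with one factor of $\eta$ or $\eta'$, or with two such factors and at most one factor of $t$. So $C^y_l$ is damped for $l\geq1$, and it extends to $\bar M$ by Lemma~\ref{Damped}.

To estimate the remainder, replace $f$ and $g$ with $f_j$ and $g_k$. By \eqref{dyadic}, each $\hbar$-derivative of the integrand produces factors bounded by products of
\[
\abs\eta/r\ ,\qquad\abs{\eta'}/r\ ,\qquad\varrho^{-c}\abs\eta\ ,\qquad\varrho^{-c}\abs{\eta'}\ ,\qquad(1+\abs t)\abs\eta\abs{\eta'}
\]
and constants, for various exponents $c$. We have $\ell_j,\ell_k\leq r^2$, the functions $r\varrho^{-c}$ are bounded, and $\abs t=O(2^j)$ on the support. So all of these factors are bounded by polynomials in $\abs\eta/\ell_j$ and $\abs{\eta'}/\ell_k$, and they are absorbed by rapid decrease. By Taylor's theorem, the remainder in $a$ is
\[
O\bigl(\hbar^{N+1}j^{-2}k^{-2}\,\mathcal E_j*\mathcal E_k\bigr)\ .
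\]

The definition of $\Op[C^y_l(f_j,g_k)]$ includes a cutoff. This differs from $1$ only where $\abs\xi$ is at least a constant times $r/\hbar$, and there $a$ itself satisfies the same bound, again by rapid decrease. Now apply Schur's test and sum over $j$ and $k$. The terms involving $f_\infty$ or $g_\infty$ are estimated in the same way, with $\eta$ or $\eta'$ set to $0$.

It remains to check the axioms of a star product. These are local, and over a ball in $\tilde W$ the line bundles exist for all $y$ and $\hbar$. Over such a ball, Lemma~\ref{Lower} shows that a series is determined by the asymptotics of its operator. So associativity and compatibility with conjugation are inherited from the operators. The unit axiom is visible in \eqref{composition}, since $\check1$ is the delta function at $\eta=0$.
\end{proof}

\subsection{Varying the Poisson structure}
\begin{thm}
\label{Sufficient}
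Let $3\leq N\leq\infty$, and suppose that $I$ satisfies the Bohr-Sommerfeld condition of order $N$ at $z$. If $X$ is a smooth submanifold near $z$, or if $\hbar k_\hbar=x(z)$ for all $\hbar\in I$, then $(\bar M,\Pi_z)$ has a quantization of order $N$ over $I$.
\end{thm}
\begin{proof}
Write $\hbar k_\hbar=\lambda_\hbar\,x(w_\hbar)$ and $y_\hbar:=(\lambda_\hbar,w_\hbar)$. By \eqref{bs}, there is a smooth curve $y(\hbar)$ in $\R\times\R^d$ such that $y(0)=(1,z)$ and
\begin{equation}
\label{curve}
y_\hbar=y(\hbar)+o(\hbar^{N-1})\ .
\end{equation}
(For $N=\infty$, use Borel's lemma.) We can assume that this curve lies in $\R\times X$. In the first case, compose it with a smooth local retraction, which preserves \eqref{curve}. In the second case, take it to be constant.

Let $\star=\sum_l\hbar^lC_l$ be the Taylor series of $\sum_l\hbar^lC_l^{y(\hbar)}$. The axioms of a star product hold identically along the curve, so $\star$ is a star product for $\Pi_z$. Define
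\[
Q_\hbar(f):=\Op(f)\oplus f\rvert_{\bar M\smallsetminus M}\ ,
\]
where $\Op$ is formed with $y=y_\hbar$, and the second summand lies in $\mathcal C(\bar M\smallsetminus M)$. For the finitely many $\hbar$ where this is not defined, let $Q_\hbar=0$.

The operator $C^y_0$ is independent of $y$, and the others are polynomial in $y$. So, by \eqref{curve},
\[
\sum_{l\leq N}\hbar^lC_l^{y_\hbar}(f,g)=\sum_{l\leq N}\hbar^lC_l(f,g)+o(\hbar^N)
\]
in $\Ci(\bar M)$. With Lemma~\ref{Product}, this proves \eqref{order}.

Lemma~\ref{Lower} gives half of \eqref{norm}. For the other half, let $c>\sup\abs f$ and write $c^2-\abs f^2=g^2$, with $g$ real and smooth. Since $Q_\hbar(1)=1$,
\[
c^2-Q_\hbar(f)^*Q_\hbar(f)=Q_\hbar(g)^2+o(1)\ ,
\]
therefore $\limsup\norm{Q_\hbar(f)}\leq c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
The manifolds and their geometric properties were established in Section~\ref{Manifolds}. Restriction to $\Ci_c(M)$ shows that (a) implies (b). Theorem~\ref{Necessary} and Lemma~\ref{Translation} show that (b) implies (c). Lemma~\ref{Translation} and Theorem~\ref{Sufficient} show that (c) implies (a) at a smooth point. If $z\in X(\Q)$, apply Theorem~\ref{Sufficient} with $\hbar^{-1}$ running over the positive multiples of $(\den z)^\kappa$.
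\end{proof}

\begin{remark}
The structures $\hbar\Pi_{y(\hbar)}$ are a nonlinear variation of the kind proposed in \cite[\S5]{planck}. For these manifolds, Theorems~\ref{Necessary} and~\ref{Sufficient} say that this proposal accounts for every possible set $I$. What can fail is the existence of a curve through enough Bohr-Sommerfeld points.
\end{remark}

\section{Examples}
\label{Examples}
In this section, \emph{quantizable} refers to a fixed order $3\leq N\leq\infty$, and to either $M$ or $\bar M$.

\subsection{Rational points}
\begin{cor}
The family $\{\Pi_z\}_{z\in X}$ has a quantizable member if and only if $X$ has a rational point. If $X(\Q)$ is finite, then $\Pi_z$ is quantizable if and only if $z\in X(\Q)$.
\end{cor}
\begin{proof}
By Theorem~\ref{Main}, rational points are quantizable, and quantizable points lie in the closure of $X(\Q)$.
\end{proof}

For instance, the circle $z_1^2+z_2^2=3$ gives a loop of Poisson structures, none of which is quantizable. For even $\kappa\geq4$, the curve $z_1^\kappa+z_2^\kappa=1$ gives a loop with exactly four quantizable members, and this statement is equivalent to Fermat's last theorem \cite{wil} for the exponent $\kappa$.

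\begin{remark}
Bhargava and Burungale \cite{b-b} have recently given a Diophantine definition of $\Z$ in $\Q$, which makes the existence of rational points undecidable. It follows from their result that no algorithm can decide, from the equations of $X$, whether the family has a quantizable member.
\end{remark}

\subsection{Fibonacci numbers}
Take $X=\R$, $\kappa=2$, and $z=\frac{1+\sqrt5}2$. With $w_i=F_{2i+1}/F_{2i}$ and $h_i=F_{2i}^2$, Cassini's identity gives
\[
w_i=\frac{1+\sqrt{5+4h_i^{-1}}}2\ .
\]
So $\Pi_z$ has a quantization of order $\infty$. This is essentially the curve used in \cite[\S5.2]{planck}. With $\kappa=4$, the same number is not approximable to order $3$, by Theorem~\ref{Line}.

\subsection{Prescribing the approximations}
From now on, $X=\R$ and $\kappa\geq4$. I will construct numbers whose good rational approximations are completely known. Let $q_s:=4^{s!}$, so that $q_{s+1}=q_s^{s+1}$.

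\begin{lem}
\label{Prescribed}
Let $b>0$ satisfy $\kappa+2b<(\kappa-1)(\kappa-2)$. For $s\in\N$, let $r_s\in[1,s+2]$ be a rational number, whose numerator is at most $q_s^b$ for large $s$. There is a real number $z$ such that, for $3\leq N\leq\infty$, $z$ is approximable to order $N$ if and only if there is an expansion
\begin{equation}
\label{expansion}
r_s=\sum_{j=0}^{N-2}c_j\,q_s^{-\kappa j}+o\bigl(q_s^{-\kappa(N-2)}\bigr)\ ,\qquad c_j\in\R\ ,
\end{equation}
along some infinite set of indices $s$. Moreover, $z$ is determined to within $3/q_{s+1}$ by $r_1,\dots,r_s$.
\end{lem}
\begin{proof}
Start with $z_0=0$. Let $p_s$ be the least odd integer with $\abs{p_s/q_s-z_{s-1}}\leq1/q_s$, and define
\[
z_s:=\frac{p_s}{q_s}+\frac{\sqrt2\,r_s}{q_s^\kappa}\ .
\]
Since $\abs{z_s-z_{s-1}}\leq2/q_s$, this converges to some $z$, with $\abs{z-z_s}\leq3/q_{s+1}$. The difference $z-p_s/q_s$ is nonzero for large $s$ and is $o(1/q_s)$, so $z$ is irrational.

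Fix $C>0$. I claim that any reduced fraction $p/q$ with $\abs{z-p/q}\leq Cq^{-\kappa}$ and $q$ sufficiently large is one of the $p_s/q_s$. To see this, choose $s$ with
\[
q_s^{2/5}\leq q<q_{s+1}^{2/5}\ .
\]
We can write $z_s-p/q=r_sq_s^{-\kappa}(\sqrt2-R)$, where $R$ is a rational number with denominator at most $q_s^bq$. Any rational number with denominator $m$ differs from $\sqrt2$ by at least $1/(3m^2)$, therefore
\[
\abs{z_s-p/q}\geq\tfrac13\,q_s^{-\kappa-2b}q^{-2}\ .
\]
For large $s$, this is at least $6/q_{s+1}$, because $q^2<q_{s+1}^{4/5}$. So $q^{\kappa-2}\leq6C\,q_s^{\kappa+2b}$. By the hypothesis on $b$, this implies that $q\leq q_s^{\kappa-1-\epsilon}$, for a fixed $\epsilon>0$ and large $s$. If $p/q\neq p_s/q_s$, then
\[
\frac1{q\,q_s}\leq\Bigl|\frac pq-\frac{p_s}{q_s}\Bigr|\leq Cq^{-\kappa}+O(s\,q_s^{-\kappa})\ .
\]
The last term is $o(1/qq_s)$ by the upper bound on $q$. So is the other term, because $q^{\kappa-1}\geq q_s^{6/5}$. This contradiction proves the claim.

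Now suppose that $(w_i,h_i)$ is an approximation as in Definition~\ref{Approximable}. Then $w_i-z=O(h_i^{-1})$ and $h_i\geq(\den w_i)^\kappa$, so for large $i$ the claim gives $w_i=p_s/q_s$ and $h_i=m\,q_s^\kappa$, with $m\in\N$ and $s\to\infty$. We have
\[
h_i\,(z-w_i)=m\bigl(\sqrt2\,r_s+O(q_s^\kappa/q_{s+1})\bigr)\ .
\]
The left side is bounded and $r_s\geq1$, so $m$ is bounded, and we can pass to a subsequence where it is constant. The error term is smaller than any power of $q_s^{-1}$, so the expansion of $w_i$ gives \eqref{expansion}. Conversely, \eqref{expansion} gives an approximation with $m=1$.
\end{proof}

\begin{cor}
For each integer $N\geq3$, there is a closed Poisson manifold with a quantization of order $N$ and none of order $N+1$. There is also a regular, real analytic, integrable Poisson manifold with this property.
\end{cor}
\begin{proof}
Take $\kappa=2N+2$, $b=\kappa(N-\frac32)+\frac12$, and $r_s=1+q_s^{-\kappa(N-3/2)}$. The hypotheses of Lemma~\ref{Prescribed} hold, since $\kappa+2b=\kappa(\kappa-4)+1$. Equation~\eqref{expansion} holds for $N$. It cannot hold for $N+1$ along any subsequence, because the exponent $N-\frac32$ is less than $N-1$ and is not an integer. Now apply Theorem~\ref{Main}.
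\end{proof}

\subsection{A line of Poisson structures}
\begin{proof}[Proof of Theorem~\ref{Line}]
By Theorem~\ref{Main}, $E_N$ is the set of numbers that are approximable to order $N$ with $\kappa=4$. It contains $\Q$.

(1) If $z\in E_3$ is irrational, then $q^4\abs{z-p/q}$ is bounded along an infinite sequence of reduced fractions. By Roth's theorem \cite{rot}, $z$ is transcendental.

Conversely, suppose that $z$ is irrational and $q^4\delta\to0$ along a sequence of reduced fractions $p/q=z+\delta$. We can assume that the $\delta$ all have the same sign. For each fraction, the numbers $h\delta$, with $h$ a positive multiple of $q^4$, form an arithmetic progression of step $q^4\delta$. So, for each $l\in\N$, the set of $d_1$ such that
\[
\abs{h\delta-d_1}<h^{-l}
\]
for one of these fractions and some such $h\geq l$ is open, and is dense in a half-line. By Baire's theorem, some $d_1$ lies in all of these sets. This gives an approximation of order $\infty$, with $d_j=0$ for $j\geq2$.

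In particular, $E_\infty$ contains the Liouville numbers. The Jarn\'\i k-Besicovitch theorem \cite{jar,bes} says that, for $e\geq2$, the numbers with infinitely many approximations $\abs{z-p/q}<q^{-e}$ form a set of dimension $2/e$. Letting $e$ tend to $4$ from both sides shows that $E_N$ has dimension $\frac12$.

(2) Enumerate the finite sequences of natural numbers by $s\in\N$, so that each comes after its proper initial segments. Write $s'\preceq s$ if $s'$ is an initial segment of $s$ or equal to it. A \emph{tree} is a subset $\mathcal T\subseteq\N$ that is closed under taking initial segments. Trees form a compact subset of $2^\N$, and those with an infinite branch form a subset that is not Borel \cite[\S27.A]{kec}.

Given a tree, define
\[
r_s:=\begin{cases}1+\sum_{s'\preceq s}q_{s'}^{-1/2}&s\in\mathcal T\\ s&s\notin\mathcal T\ .\end{cases}
\]
Lemma~\ref{Prescribed} applies with $b=\frac34$, and it gives a number $z(\mathcal T)$ that depends continuously upon $\mathcal T$.

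If $\mathcal T$ has an infinite branch, then $r_s$ converges along it to some $c_0$, and $\abs{r_s-c_0}\leq2q_{s+1}^{-1/2}$. This is smaller than any power of $q_s^{-1}$, so $z(\mathcal T)\in E_\infty$.

Conversely, suppose that $z(\mathcal T)\in E_3$. Then $r_s=c_0+O(q_s^{-4})$ along an infinite set of indices. All but finitely many of these lie in $\mathcal T$, because $r_s$ is bounded on this set. Let $s<s''$ be two large ones, and suppose that $s\not\preceq s''$. Let $s'\leq s$ be the least index that is an initial segment of exactly one of them. Then
\[
\abs{r_s-r_{s''}}\geq q_{s'}^{-1/2}-\sum_{j>s'}q_j^{-1/2}\geq\tfrac14\,q_{s'}^{-1/2}\geq\tfrac14\,q_s^{-1/2}\ ,
\]
which contradicts $r_s-r_{s''}=O(q_s^{-4})$. So the large indices form an infinite chain, and $\mathcal T$ has an infinite branch.

If $E_\infty\subseteq E\subseteq E_3$, then the inverse image of $E$ under $\mathcal T\mapsto z(\mathcal T)$ is therefore exactly the set of trees with an infinite branch. So $E$ is not Borel.

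(3) By Theorems~\ref{Necessary} and~\ref{Sufficient}, a sequence $\hbar_i\to0$ supports a quantization of $\Pi_z$ of order $3$ if and only if the following is true for some rational $c\in\Lambda$. Let $k_i\in\Lambda_\Z$ be obtained by rounding the coordinates of $\hbar_i^{-1}x(z)+c$ to the nearest integers. Then $k_i\in V$ for large $i$, the limit $c_0=\lim_i\bigl(k_i-\hbar_i^{-1}x(z)\bigr)$ exists, and $\hbar_i^{-1}\bigl(k_i-\hbar_i^{-1}x(z)-c_0\bigr)$ converges.

This is a Borel condition on the pair consisting of $z$ and the sequence. Given a map as in the statement, the set of $z$ at which its value satisfies this condition would be a Borel set between $E_\infty$ and $E_3$. By (2), there is no such set.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bes} A.~S. Besicovitch, Sets of fractional dimensions (IV): on rational approximation to real numbers, \emph{J. London Math. Soc.} 9 (1934).
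\bibitem{b-b} M. Bhargava, A. Burungale, A Diophantine definition of $\Z$ in $\Q$, arXiv:2611.16130.
\bibitem{bnpw} M. Bordemann, N. Neumaier, M.~J. Pflaum, S. Waldmann, On representations of star product algebras over cotangent spaces on Hermitian line bundles, arXiv:math/9811055.
\bibitem{car} H. Cartan, Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes, \emph{Bull. Soc. Math. France} 85 (1957).
\bibitem{fed} B. Fedosov, \emph{Deformation Quantization and Index Theory}, Akademie Verlag, 1996.
\bibitem{f-r-w} M. Foreman, D.~J. Rudolph, B. Weiss, The conjugacy problem in ergodic theory, \emph{Ann. of Math.} 173 (2011).
\bibitem{groupoid} E. Hawkins, A groupoid approach to quantization, arXiv:math/0612363.
\bibitem{sphere} E. Hawkins, An obstruction to quantization of the sphere, arXiv:0706.2946.
\bibitem{planck} E. Hawkins, Quantization of Planck's constant, arXiv:1309.1068.
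\bibitem{h-h} E. Hawkins, A. Haynes, Deformation quantization and irrational numbers, arXiv:1105.5541.
\bibitem{jar} V. Jarn\'\i k, Diophantische Approximationen und Hausdorffsches Mass, \emph{Mat. Sbornik} 36 (1929).
\bibitem{k-o} M.~V. Karasev, T.~A. Osborn, Symplectic areas, quantization, and dynamics in electromagnetic fields, \emph{J. Math. Phys.} 43 (2002).
\bibitem{kec} A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.
\bibitem{kha} M. Khalkhali, Lectures on noncommutative geometry, arXiv:math/0702140.
\bibitem{kon} M. Kontsevich, Deformation quantization of Poisson manifolds, \emph{Lett. Math. Phys.} 66 (2003).
\bibitem{l-r} N.~P. Landsman, B. Ramazan, Quantization of Poisson algebras associated to Lie algebroids, arXiv:math-ph/0001005.
\bibitem{li} H. Li, Strict quantizations of almost Poisson manifolds, arXiv:math/0303078.
\bibitem{m-p} M. M\u antoiu, R. Purice, The magnetic Weyl calculus, \emph{J. Math. Phys.} 45 (2004).
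\bibitem{mne} N.~E. Mn\"ev, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, \emph{Lecture Notes in Math.} 1346 (1988).
\bibitem{n-n-p} T. Natsume, R. Nest, I. Peter, Strict quantizations of symplectic manifolds, \emph{Lett. Math. Phys.} 66 (2003).
\bibitem{rie} M.~A. Rieffel, Deformation quantization of Heisenberg manifolds, \emph{Comm. Math. Phys.} 122 (1989).
\bibitem{rot} K.~F. Roth, Rational approximations to algebraic numbers, \emph{Mathematika} 2 (1955).
\bibitem{vak} R. Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, \emph{Invent. Math.} 164 (2006).
\bibitem{wei} A. Weinstein, Symplectic groupoids, geometric quantization, and irrational rotation algebras, in \emph{Symplectic Geometry, Groupoids, and Integrable Systems}, Springer, 1991.
\bibitem{wil} A. Wiles, Modular elliptic curves and Fermat's last theorem, \emph{Ann. of Math.} 141 (1995).
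\end{thebibliography}

\end{document}
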